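\documentclass{article}

\usepackage{fullpage}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{enumitem}
\usepackage{cite}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\bE}{\mathbf{E}}
\newcommand{\bP}{\mathbf{P}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\Reff}{R_{\rm eff}}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}

\begin{document}

\title{Roughness and entropic repulsion of the integer-valued free field\\ on recurrent fractal graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Take the Gaussian free field on a graph and require its values to be integers. Fr\"ohlich and Spencer showed that on $\Z^2$ this constraint does not localize the field at high temperature. We prove their theorem on every graph of polynomial growth whose spectral dimension is less than two, or whose annuli have bounded capacity. No planarity, symmetry or Harnack inequality is assumed. At small inverse temperature $\beta$ the constraint removes at most a fraction $e^{-c/\beta}$ of the covariance, and the integer field dominates $1-\sqrt\beta$ times the real field in convex order, in any domain and under any boundary condition. In particular, a Sierpinski carpet graph has a rough phase if and only if its spectral dimension is at most two. We deduce the order of the maximum, and of the height above a hard wall, on all recurrent graphs with sub-Gaussian heat kernel bounds, including those of spectral dimension exactly two.
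\end{abstract}

\section{Introduction}

Let $\cG=(V,E)$ be a connected, locally finite graph, and let $U\subsetneq V$ be finite. We identify $\R^U$ with the functions on $V$ that vanish outside $U$. After orienting the edges arbitrarily, write $\nabla_e f$ for the increment of $f$ along $e$, and put $\cE(f)=\sum_{e\in E}(\nabla_e f)^2$. The inverse of this quadratic form on $\R^U$ is the Green's function $G_U$ of simple random walk killed on leaving $U$.

At inverse temperature $\beta>0$, the \emph{real free field} $\varphi$ is the centered Gaussian vector in $\R^U$ with covariance $\beta^{-1}G_U$. The \emph{integer-valued free field} $h$ has the law
\begin{equation}\label{eq:model}
\PP^{\zeta}(h)\ \propto\ \exp\Big(-\frac{\beta}{2}\,\cE(h)+\langle\zeta,h\rangle\Big),\qquad h\in\Z^U .
\end{equation}
Here $\zeta\in\R^U$ is an external field, and we drop the superscript when $\zeta=0$. Any boundary condition outside $U$ can be absorbed into $\zeta$.

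Both fields model a random surface over $\cG$, but they can behave very differently. The real field fluctuates without bound on every infinite recurrent graph. The integer field may instead lock onto a single level. We call it \emph{rough} if its variance at a vertex diverges as $U$ grows. Which alternative holds also governs \emph{entropic repulsion}, since a hard wall lifts a surface by the size of its downward fluctuations.

We first recall what is known. Gaussian domination bounds the covariance of $h$ by that of $\varphi$ \cite{FP,vEL}, so $h$ is never rough on a transient graph. On $\Z^2$, a Peierls argument localizes $h$ at large $\beta$. Fr\"ohlich and Spencer \cite{FS} proved that at small $\beta$, in a box of side $L$,
\begin{equation}\label{eq:FS}
\Var(h_0)\ \geq\ c\,\beta^{-1}\log L .
\end{equation}
This is the height function form of the Berezinskii--Kosterlitz--Thouless transition. Their multiscale expansion is presented in \cite{KP}. Wirth \cite{Wirth} used it to show that the maximum of $h$ has order $\log L$, and Garban and Sep\'ulveda \cite{GS} extended it to shifted copies of $\Z$. A second approach, based on planar topology, covers periodic planar and almost planar graphs \cite{Lammers,AHPS,vEL}, as well as percolative disorder on $\Z^2$ \cite{DEG}. On $\Z^2$ the scaling limit is known to be Gaussian at high temperature \cite{BPR}, and the preprint \cite{OAI} treats the whole rough phase. All of these works use a Euclidean or periodic structure.

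On fractals, attention has gone to the real field. Kumagai and Zeitouni \cite{KZ} studied its maximum on strongly recurrent graphs. Chen and Ugurcan \cite{CU} took up the hard wall problem of \cite{BDZ} on transient Sierpinski carpets. They asked which lattice arguments survive without translation invariance, and raised the problem of maxima and entropic repulsion at spectral dimension two.

Our aim is to prove \eqref{eq:FS}, in a stronger form, from bounds on volume and resistance alone, and then to apply it to the hard wall problem on recurrent fractals. The proof is self-contained, and gives in particular a short proof of the theorem on $\Z^2$. As in \cite{FS} we pass to the dual Coulomb gas. Two ideas then replace the expansion:
\begin{itemize}
\item \emph{Dilution.} If a charge at a given site has large self-energy, we may forbid it with probability close to one. This is an inequality with \emph{independent} coins, so no ratio of partition functions has to be carried from one scale to the next.
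\item \emph{Flows.} By Thomson's principle, both extracting self-energy and merging nearby charges can be paid for by raising the conductances near the remaining sites. These sites are so sparse that the expected total payment is small.
\end{itemize}

\emph{Notation.} The letters $c,C$ stand for positive constants whose values are not tracked, and $f\asymp g$ means $cg\leq f\leq Cg$. We write $d$ for the graph distance and $B(x,r)$ for a closed ball. Symmetric matrices are ordered as quadratic forms.

\subsection{Recurrent graphs and Sierpinski carpets}

\subsubsection{Volume and resistance conditions}

For disjoint $S,T\subset V$, let $\Reff(S,T)^{-1}=\inf\{\cE(\chi):\chi|_S=1,\ \chi|_T=0\}$. Fix $D\geq1$ and $a\in(0,1]$. Each of the following conditions is understood to hold for all $x\in V$ and $r\geq2$:
\begin{itemize}[leftmargin=45pt]
\item[(V)] $|B(x,r)|\leq r^D$.
\item[(R1)] $\Reff\big(x,B(x,r)^c\big)\geq a\exp\big((\log r)^a\big)$.
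\item[(R2)] $\Reff\big(B(x,r),B(x,2r)^c\big)\geq a$.
\end{itemize}
We call $\cG$ \emph{admissible} if it satisfies (V) and at least one of (R1), (R2). Its degrees are then at most $\Delta:=2^D$.

Let $p_n(x,y)$ be the transition probability of simple random walk divided by $\deg(y)$. Then
$$\Reff(x,B(x,r)^c)=G_{B(x,r)}(x,x)\geq\sum_{n\leq r}p_n(x,x).$$
So (R1) holds as soon as $\inf_x p_{2n}(x,x)\geq cn^{-\alpha}$ for some $\alpha<1$, that is, when the spectral dimension is less than two in this purely on-diagonal sense. Condition (R2) covers the critical case, in which resistances may grow only logarithmically. It holds on $\Z^2$. Neither condition restricts the growth exponent $D$.

\subsubsection{Fractal graphs}

We call an infinite graph of bounded degree a \emph{fractal graph}, with dimensions $d_h\geq1$ and $d_w\geq2$, if $|B(x,r)|\asymp r^{d_h}$ for $r\geq1$ and, for $n\geq\max(1,d(x,y))$,
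\begin{equation}\label{eq:HK}
p_n(x,y)+p_{n+1}(x,y)\ \asymp\ n^{-d_h/d_w}\exp\Big(-c\,\big(d(x,y)^{d_w}/n\big)^{1/(d_w-1)}\Big).
\end{equation}
The constant in the exponent may differ between the upper and lower bounds. The \emph{spectral dimension} is $d_s=2d_h/d_w$. A fractal graph with $d_s\leq2$ satisfies (V) and (R2); see Proposition \ref{prop:fractal}.

The main examples are the generalized Sierpinski carpet graphs, in any ambient dimension \cite{BB}. In terms of the length, mass and resistance scale factors $\ell_F,m_F,\rho_F$ of the carpet, one has $d_h=\log m_F/\log\ell_F$ and $d_w=\log(m_F\rho_F)/\log\ell_F$. Thus $d_s\leq2$ means $\rho_F\geq1$, the range complementary to that of \cite{CU}. Barlow \cite{Barlow} constructed fractal graphs for all $2\leq d_w\leq d_h+1$. These include graphs with $d_s=2$ and arbitrarily large $d_h$.

\subsection{Main results}

Our first result says that at high temperature the integer constraint costs only an exponentially small fraction of the covariance, at all scales at once.

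\begin{theorem}\label{thm:cov}
Let $\cG$ be admissible. There are $\beta_0,c_0>0$, depending only on $D$ and $a$, such that for all $\beta\leq\beta_0$, all finite $U\subsetneq V$ and all $g\in\R^U$,
\begin{equation}\label{eq:cov}
\big(1-e^{-c_0/\beta}\big)\Var\langle\varphi,g\rangle\ \leq\ \Var\langle h,g\rangle\ \leq\ \Var\langle\varphi,g\rangle .
\end{equation}
The lower bound also holds under $\PP^\zeta$ for every $\zeta\in\R^U$.
\end{theorem}

The error term has the right form even when $U$ is a single vertex. The uniformity in $\zeta$ allows us to pass from variances to arbitrary convex observables.

\begin{theorem}\label{thm:convex}
Let $\cG$ be admissible. There is $\beta_1=\beta_1(D,a)\in(0,1/4]$ such that for all $\beta\leq\beta_1$, all finite $U\subsetneq V$, all $\zeta\in\R^U$ and every convex $\Phi:\R^U\to\R$,
$$\EE^\zeta\,\Phi\big(h-\EE^\zeta h\big)\ \geq\ \EE\,\Phi\big((1-\sqrt\beta)\,\varphi\big).$$
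\end{theorem}

For instance, $\EE\max_W h\geq(1-\sqrt\beta)\,\EE\max_W\varphi$ for every nonempty $W\subset U$. Lower bounds of this kind for the real field therefore transfer to the integer field with almost no loss.

We now specialize to fractal graphs. Fix $o\in V$, and for an integer $r$ take $U=B(o,2r)$ and $W=B(o,r)$. Let $\Omega^+=\{h_x\geq0\text{ for all }x\in W\}$ be the hard wall event, and let $\bar h=|W|^{-1}\sum_{x\in W}h_x$. The scales $\psi(r)$ and $H(r)$ are defined in Table \ref{tab:scales}.

\begin{table}[ht]
\centering
\renewcommand{\arraystretch}{1.2}
\begin{tabular}{lcc}
 & $d_s<2$ & $d_s=2$\\ \hline
Example & Standard planar carpet & $\Z^2$\\
Variance scale $\psi(r)$ & $r^{d_w-d_h}$ & $\log r$\\
Height scale $H(r)$ & $r^{(d_w-d_h)/2}$ & $\log r$
\end{tabular}
\caption{The scales of the rough phase.}
\label{tab:scales}
\end{table}

\begin{theorem}\label{thm:wall}
Let $\cG$ be a fractal graph.
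\begin{enumerate}[label={(\roman*)}]
\item If $d_s>2$, then $\Var(h_o)$ is bounded in $r$ for every $\beta>0$.
\item If $d_s\leq2$ and $\beta$ is small enough, then as $r\to\infty$,
$$\Var(h_o)\asymp\psi(r),\qquad \EE\max_{x\in W}h_x\asymp H(r),\qquad \EE\big[\,\bar h\ \big|\ \Omega^+\big]\asymp H(r).$$
The constants depend only on $\cG$ and $\beta$. The same estimates hold for $\varphi$ at every $\beta$.
\end{enumerate}
\end{theorem}

Thus a Sierpinski carpet graph has a rough phase exactly when $\rho_F\geq1$. If $\rho_F>1$, a wall of side $\ell_F^N$ lifts the rough surface to a height of order $\rho_F^{N/2}$. At $d_s=2$, part (ii) answers the question of \cite{CU} on fractal graphs up to constant factors, for both fields.

Some problems remain open here. We do not identify the leading constants in Theorem \ref{thm:wall}, which are known for the real field on $\Z^2$ \cite{BDG}. We also do not know whether (R1) can be weakened to $\Reff(x,B(x,r)^c)\geq a\log r$, as the energy--entropy heuristic suggests.

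The paper proceeds as follows. Section \ref{sec:gas} develops the comparison inequalities for Coulomb gases and combines them into one deterministic step, Lemma \ref{lem:main}. Section \ref{sec:cov} iterates this step to prove Theorem \ref{thm:cov}. Theorems \ref{thm:convex} and \ref{thm:wall} are proved in Sections \ref{sec:convex} and \ref{sec:wall}. The known results that we use are stated in the Appendix.

\section{Coulomb gases and Green forms}\label{sec:gas}

In this section $\cG$ satisfies (V), and $U$ and a test function $f\in\R^U$ are fixed.

\emph{Notation.} Let $A\subset U$, and let $Q$ be a quadratic form that is positive definite on $\R^A\subset\R^U$. We write
$$M(Q,A)=\frac{\sum_{q\in\Z^A}\langle q,f\rangle^2e^{-Q(q)/2}}{\sum_{q\in\Z^A}e^{-Q(q)/2}},\qquad M(Q,\emptyset)=0.$$
One should think of $q$ as a configuration of charges, and of $A$ as the set of sites allowed to carry one.

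\subsection{Green forms and duality}

Given conductances $\kappa:E\to(0,\infty)$, put $\cE_\kappa(u)=\sum_e\kappa_e(\nabla_eu)^2$. We call $\theta:E\to\R$ a \emph{flow for} $q\in\R^U$ if $\sum_e\theta_e\nabla_eu=\langle q,u\rangle$ for all $u\in\R^U$. The \emph{Green form} $Q_\kappa$ is the inverse of $\cE_\kappa$ on $\R^U$. Thomson's principle states that
\begin{equation}\label{eq:thomson}
Q_\kappa(q)=\min\Big\{\sum_e\theta_e^2/\kappa_e:\ \theta\text{ is a flow for }q\Big\}.
\end{equation}
Testing against the indicator of a vertex shows that every flow for $q$ satisfies
\begin{equation}\label{eq:star}
q_x^2\leq\Delta\sum_{e\ni x}\theta_e^2\qquad(x\in U).
\end{equation}

From now on let $b=\beta/(4\pi^2)$. For the constant conductance $b$ we have $Q_b(q)=b^{-1}\langle q,G_Uq\rangle$. If $g=\beta G_U^{-1}f$, then $\Var\langle\varphi,g\rangle=\beta\cE(f)$, and Proposition \ref{prop:poisson} gives
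\begin{equation}\label{eq:dual}
\Var\langle h,g\rangle=\beta\,\cE(f)-4\pi^2M(Q_b,U).
\end{equation}
So we have to show that $M(Q_b,U)$ is a small multiple of $b\,\cE(f)$.

\subsection{Comparison of Coulomb gases}

We use two facts from \cite{RSD}, recalled in Proposition \ref{prop:RSD}. A linear tilt can only increase the covariance of a centered lattice Gaussian, and
\begin{equation}\label{eq:mono}
Q\geq Q'\text{ on }\R^A\quad\Longrightarrow\quad M(Q,A)\leq M(Q',A).
\end{equation}
The next lemma trades self-energy for sparsity. It is close in spirit to Wells' inequality, which is used in \cite{DEG} to compare diluted and homogeneous systems.

\begin{lemma}[Dilution]\label{lem:dilute}
Let $Q$ be positive definite on $\R^A$, and let $Y\subset A$, $t\geq2$ and $2e^{-t/2}\leq p\leq1$. Obtain $A'$ from $A$ by deleting each point of $Y$ independently with probability $1-p$. Then, with $\bE$ denoting the average over $A'$,
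$$M\Big(Q+2t\sum_{y\in Y}q_y^2,\ A\Big)\ \leq\ \bE\,M(Q,A').$$
\end{lemma}

\begin{proof}
Treating the points of $Y$ one after another, we may assume that $Y=\{y\}$. For $n\in\Z$, let $Z_n$ be the sum of $e^{-Q(q)/2}$ over $\{q\in\Z^A:q_y=n\}$. Let $M_n$ be the mean of $\langle q,f\rangle^2$ under these weights. Then $M_0=M(Q,A\setminus\{y\})$.

Given $q_y=n$, the remaining charges form a linear tilt of the centered lattice Gaussian on $\Z^{A\setminus\{y\}}$. Hence $M_n\geq M_0$ by Proposition \ref{prop:RSD}(i). Completing the square and using \eqref{eq:thetamax} gives $Z_n\leq Z_0$. Now consider
$$\delta(s):=M(Q+sq_y^2,A)-M_0=\frac{\sum_{n\neq0}e^{-sn^2/2}Z_n(M_n-M_0)}{\sum_ne^{-sn^2/2}Z_n}.$$
All terms of the numerator are nonnegative, so its value at $s=2t$ is at most $e^{-t/2}$ times its value at $s=t$. For $s\geq2$ the denominator lies in $[Z_0,2Z_0]$. Therefore
$$\delta(2t)\leq2e^{-t/2}\delta(t)\leq p\,\delta(0),$$
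where the last step uses \eqref{eq:mono}. This says that $M(Q+2tq_y^2,A)\leq(1-p)M_0+pM(Q,A)$.
\end{proof}

\subsection{The main lemma}

One step of our scheme moves the charges on a set $S$ to nearby sites or out of $U$, and then dilutes a set $Y$ of the remaining sites. The data are as follows.
\begin{itemize}
\item Conductances $\kappa\leq K$, a set $A\subset U$, a length $L\geq18\Delta$ and a number $K'\geq L^{D+2}K$. Let $F$ be the set of edges having both endpoints in $B(x,L)$ for some $x\in A$. Put $\kappa'=K'$ on $F$ and $\kappa'=\kappa$ elsewhere.
\item A set $S\subset A$ and a map $T:S\to(A\setminus S)\cup U^c$ with $d(x,Tx)\leq L$.
\item Numbers $t,p$ as in Lemma \ref{lem:dilute}, a set $Y\subset A\setminus S$, and functions $\chi_y\in\R^U$ for $y\in Y$. On $A$, the function $\chi_y$ equals the indicator of $\{y\}\cup T^{-1}(y)$. The gradients $\nabla\chi_y$ are supported on disjoint subsets of $F$, and $\cE_\kappa(\chi_y)\leq1/(6t)$.
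\end{itemize}
The functions $\chi_y$ play the part of the spin waves of \cite{MS,FS}.

\begin{lemma}[The main lemma]\label{lem:main}
Obtain $A'$ from $A\setminus S$ by deleting each point of $Y$ independently with probability $1-p$. Then
$$M(Q_\kappa,A)\ \leq\ \bE\,M(Q_{\kappa'},A')+K'\sum_{e\in F}(\nabla_ef)^2 .$$
\end{lemma}

\begin{proof}
For $q\in\R^A$, define $q'\in\R^{A\setminus S}$ by moving each charge $q_x$, $x\in S$, to $Tx$ and discarding whatever leaves $U$. The map $q\mapsto(q',q|_S)$ is a linear bijection that takes $\Z^A$ onto $\Z^{A\setminus S}\times\Z^S$. We claim that
\begin{equation}\label{eq:forms}
Q_\kappa(q)\ \geq\ Q_{\kappa'}(q')+2t\sum_{y\in Y}(q'_y)^2+\frac1{6\Delta K}\sum_{x\in S}q_x^2 .
\end{equation}
Let $\theta$ attain the minimum in \eqref{eq:thomson}, and let $X=\sum_{e\in F}\theta_e^2/\kappa_e$ be its energy on $F$. We spend one third of $X$ on each term in \eqref{eq:forms}.

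Every edge at a point of $A$ belongs to $F$, so \eqref{eq:star} gives
\begin{equation}\label{eq:third1}
\sum_{x\in S}q_x^2\leq2\Delta KX .
\end{equation}
Next, $q'_y=\langle q,\chi_y\rangle=\sum_e\theta_e\nabla_e\chi_y$ for $y\in Y$. The Cauchy--Schwarz inequality and the disjointness of the supports give
\begin{equation}\label{eq:third2}
6t\sum_{y\in Y}(q'_y)^2\leq X .
\end{equation}
Finally, choose a geodesic from each $x\in S$ to $Tx$, and let $j_x$ be the unit flow along it, signed so that $\sum_ej_x(e)\nabla_eu=u_x-u_{Tx}$. Each geodesic consists of at most $L$ edges, all in $F$. By (V), each edge lies on at most $L^D$ of the geodesics. Hence $J=\sum_{x\in S}q_xj_x$ is supported on $F$, and
\begin{equation}\label{eq:paths}
\sum_eJ_e^2\leq L^{D+1}\sum_{x\in S}q_x^2,\qquad \sum_{x\in S}(f_x-f_{Tx})^2\leq L^{D+1}\sum_{e\in F}(\nabla_ef)^2 .
\end{equation}
Since $\theta-J$ is a flow for $q'$, we obtain from \eqref{eq:third1} and \eqref{eq:paths} that
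$$Q_{\kappa'}(q')\leq Q_\kappa(q)-X+\frac2{K'}\big(KX+2\Delta KL^{D+1}X\big)\leq Q_\kappa(q)-\frac23X .$$
Together with \eqref{eq:third1} and \eqref{eq:third2}, this proves \eqref{eq:forms}.

By \eqref{eq:mono}, we may replace $Q_\kappa$ by the right side of \eqref{eq:forms}. Under the new weights, $q'$ and the variables $q_x$, $x\in S$, are independent and centered. Each $q_x$ has variance at most $6\Delta K$, by \eqref{eq:domination}. As $\langle q,f\rangle=\langle q',f\rangle+\sum_{x\in S}q_x(f_x-f_{Tx})$, it follows that
$$M(Q_\kappa,A)\leq M\Big(Q_{\kappa'}+2t\sum_{y\in Y}q_y^2,\ A\setminus S\Big)+6\Delta K\sum_{x\in S}(f_x-f_{Tx})^2 .$$
Apply Lemma \ref{lem:dilute} to the first term. For the second, use \eqref{eq:paths} and $6\Delta KL^{D+1}\leq K'$.
\end{proof}

\section{Proof of Theorem \ref{thm:cov}}\label{sec:cov}

The upper bound in \eqref{eq:cov} is immediate from \eqref{eq:dual}. By Proposition \ref{prop:RSD}(i), it suffices to prove the lower bound for $\zeta=0$. We do so by applying Lemma \ref{lem:main} on a rapidly increasing sequence of scales. Grouping rare sites into isolated islands is a standard device of multiscale analysis, which appears in another form in \cite{FS}.

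\emph{Notation.} Fix one of (R1), (R2) that holds. Put $\gamma=3D+5$, and define $L_k=e^{\ell_k}$ for $k\geq0$ by
$$\ell_1=\frac1{32\gamma\Delta b},\qquad \ell_{k+1}=\begin{cases}\ell_k^{2/a}&\text{under (R1)},\\ 2\ell_k&\text{under (R2)}.\end{cases}$$
The recursion at $k=0$ determines $\ell_0$. Further, let
$$m_k=\Big\lceil\frac{2\ell_{k+2}}{\ell_{k+1}}\Big\rceil,\qquad R_k=\frac{L_{k+1}}{10m_k},\qquad K_k=2bL_k^{2D+4},\qquad t_k=4\gamma\ell_{k+1},\qquad \pi_k=\frac13L_{k+1}^{-\gamma}.$$
Note that $L_0\to\infty$ as $\beta\to0$, and that $m_k$ is bounded by a fixed power of $\ell_k$. We take $\beta$ small, depending only on $D$ and $a$. Then for all $k\geq0$,
\begin{equation}\label{eq:scales}
L_{k+1}\geq L_k^2\geq18\Delta,\qquad R_k\geq4L_{k+1}^{1/2}\geq4L_k,\qquad K_{k+1}\geq L_{k+1}^{D+2}K_k,\qquad \pi_k\geq2e^{-t_k/2}.
\end{equation}
Let $\xi_k(x)$, for $k\geq0$ and $x\in V$, be independent Bernoulli variables with mean $\pi_k$. We call them \emph{coins}, and write $\bP$ and $\bE$ for their law and expectation. We also fix a total order on $V$.

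\subsection{Coarse graining}

We construct random sets $U\supset A_0\supset A_1\supset\cdots$ and conductances $2b\leq\kappa_k\leq K_k$, such that $(A_k,\kappa_k)$ depends only on $\xi_0,\dots,\xi_k$.

Start with $\kappa_0=2b$ and $A_0=\{x\in U:\xi_0(x)=1\}$. By \eqref{eq:star} we have $Q_{2b}(q)\geq(4\Delta b)^{-1}\sum_xq_x^2=2t_0\sum_xq_x^2$. Since $Q_b=2Q_{2b}$, \eqref{eq:mono} and Lemma \ref{lem:dilute} give
\begin{equation}\label{eq:start}
M(Q_b,U)\leq\bE\,M(Q_{\kappa_0},A_0).
\end{equation}

Suppose that $A_k$ and $\kappa_k$ have been defined. Join two points of $A_k$ when their distance is at most $3R_k$, and call the resulting components \emph{islands}.
\begin{itemize}
\item An island is \emph{small} if it can be covered by at most $m_k$ balls of radius $2L_k$ centered at its own points. Its diameter is then at most $m_k(3R_k+4L_k)\leq4m_kR_k$.
\item An island is \emph{regular} if it is small and $B(x,R_k)\subset U$ for each of its points $x$. Its first point in the order on $V$ is its \emph{leader}.
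\item A vertex $x$ is \emph{$k$-good} if there is $\chi:V\to[0,1]$ with
\begin{equation}\label{eq:good}
\chi=1\text{ on }B(x,2L_k),\qquad\chi=0\text{ outside }B(x,R_k),\qquad\cE_{\kappa_k}(\chi)\leq\frac1{6m_kt_{k+1}} .
\end{equation}
\end{itemize}

The set $S_k$ consists of two kinds of points. The first are the points of regular islands other than the leaders, and $T$ sends each of them to its leader. The second are the points of $A_k$ that lie in no regular island and are within distance $5m_kR_k$ of $U^c$, and $T$ sends each of them to a nearest point of $U^c$. Let $Y_k$ be the set of leaders of those regular islands whose points are all $k$-good. Put
$$A_{k+1}=(A_k\setminus S_k)\setminus\{y\in Y_k:\xi_{k+1}(y)=0\}.$$
Let $F_k$ be the set of edges having both endpoints in $B(x,L_{k+1})$ for some $x\in A_k$. Put $\kappa_{k+1}=K_{k+1}$ on $F_k$ and $\kappa_{k+1}=\kappa_k$ elsewhere.

For $y\in Y_k$, let $\chi_y$ be the maximum of the functions \eqref{eq:good} attached to the centers of at most $m_k$ balls covering the island of $y$. The energy of a maximum is at most the sum of the energies, so $\cE_{\kappa_k}(\chi_y)\leq1/(6t_{k+1})$. The function $\chi_y$ equals $1$ on the island, and it is supported in the $R_k$-neighborhood of the island, which lies in $U$. Distinct islands are more than $3R_k$ apart. Hence $\chi_y$ vanishes on the rest of $A_k$, and the gradients $\nabla\chi_y$ have disjoint supports contained in $F_k$.

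By \eqref{eq:scales}, Lemma \ref{lem:main} now applies conditionally on $\xi_0,\dots,\xi_k$, with $L=L_{k+1}$, $t=t_{k+1}$ and $p=\pi_{k+1}$. Taking expectations,
\begin{equation}\label{eq:step}
\bE\,M(Q_{\kappa_k},A_k)\leq\bE\,M(Q_{\kappa_{k+1}},A_{k+1})+K_{k+1}\sum_e\bP(e\in F_k)(\nabla_ef)^2 .
\end{equation}

\subsection{Lower bound}

It remains to show that the sets $A_k$ are sparse. We first check that the construction is local.

\begin{lemma}\label{lem:local}
The event $\{z\in A_k\}$ depends only on the coins in $B(z,L_k)$. If $v$ is either endpoint of $e$, then $\kappa_k(e)$ depends only on the coins in $B(v,2L_k)$.
\end{lemma}

\begin{proof}
We use induction, the case $k=0$ being clear. The value $\kappa_{k+1}(e)$ is determined by $\kappa_k(e)$ and $A_k\cap B(v,L_{k+1})$. This gives the second statement at level $k+1$.

A small island has diameter at most $4m_kR_k$, and links have length at most $3R_k$. So $A_k\cap B(z,7m_kR_k)$ determines whether $z$ lies in a small island, and determines that island if it does. Whether the points of this island are $k$-good depends on $\kappa_k$ only through edges that meet $B(z,5m_kR_k)$. These data and $\xi_{k+1}(z)$ decide whether $z\in A_{k+1}$. Since $7m_kR_k+2L_k\leq L_{k+1}$, the first statement follows.
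\end{proof}

\begin{lemma}\label{lem:sparse}
If $\beta$ is small enough, depending only on $D$ and $a$, then for all $k\geq0$, $z\in V$ and $e\in E$,
\begin{equation}\label{eq:sparse}
\bP(z\in A_k)\leq L_{k+1}^{-\gamma},\qquad K_{k+1}\,\bP(e\in F_k)\leq\frac{2b}{L_{k+1}} .
\end{equation}
\end{lemma}

\begin{proof}
By (V) and a union bound, the first inequality implies
$$K_{k+1}\bP(e\in F_k)\leq2bL_{k+1}^{2D+4}L_{k+1}^{D-\gamma},$$
which is the second. The first holds for $k=0$. Assume it at all levels up to $k$.

\textbf{Step 1.} We show that for every $x\in V$,
\begin{equation}\label{eq:bad}
\bP(x\text{ is not $k$-good})\leq L_{k+2}^{-2\gamma}.
\end{equation}

Suppose first that we are in case (R1). Since $R_k/2\geq L_{k+1}^{1/2}$, each $y\in B(x,2L_k)$ has a $[0,1]$-valued function that equals $1$ at $y$, vanishes outside $B(y,R_k/2)\subset B(x,R_k)$, and has energy at most
$$a^{-1}\exp\big(-(\ell_{k+1}/2)^a\big)\leq a^{-1}e^{-\ell_k^2/2}.$$
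The maximum $\chi$ of these functions satisfies
$$\cE_{\kappa_k}(\chi)\leq K_k(2L_k)^Da^{-1}e^{-\ell_k^2/2}\leq e^{-\ell_k^2/4}.$$
As $6m_kt_{k+1}$ is bounded by a fixed power of $\ell_k$, every vertex is $k$-good once $L_0$ is large.

Now suppose that we are in case (R2). Here $m_k=4$, $R_k=L_k^2/40$ and $6m_kt_{k+1}=384\gamma\ell_k$. Let $n=\lfloor\ell_k/3\rfloor\geq\ell_k/4$, and put $r_i=10^iL_k$ for $1\leq i\leq n$. Then $2r_n\leq2L_k^{1.8}\leq R_k$. Choose $\chi_i:V\to[0,1]$ equal to $1$ on $B(x,r_i)$ and to $0$ outside $B(x,2r_i)$, with $\cE(\chi_i)\leq1/a$.

The gradients $\nabla\chi_i$ have disjoint supports. By Lemma \ref{lem:local}, the variable $\cE_{\kappa_k}(\chi_i)$ depends only on the coins at distance between $r_i/2$ and $3r_i$ from $x$. These shells are disjoint, so the $n$ variables are independent. The induction hypothesis gives
$$\bE\big[\kappa_k(e)-2b\big]\leq\sum_{j<k}K_{j+1}\bP(e\in F_j)\leq\frac{4b}{L_1}.$$
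Since $\kappa_k\geq2b$, Markov's inequality shows that $\cE_{\kappa_k}(\chi_i)>4b/a$ with probability at most $2/L_1$. The probability that this happens for more than $n/2$ indices is at most
$$2^n(2/L_1)^{n/2}\leq(8/L_1)^{\ell_k/8}\leq e^{-8\gamma\ell_k}=L_{k+2}^{-2\gamma},$$
provided that $L_1\geq8e^{64\gamma}$. Outside this event, let $\chi$ be the average of those $\chi_i$ for which $\cE_{\kappa_k}(\chi_i)\leq4b/a$. Disjointness of the supports gives
$$\cE_{\kappa_k}(\chi)\leq\frac{8b}{an}\leq\frac{32b}{a\ell_k}\leq\frac1{384\gamma\ell_k}$$
for small $b$. So $x$ is $k$-good, and \eqref{eq:bad} follows.

\textbf{Step 2.} Let $z\in A_{k+1}$, and consider its island in $A_k$. A small island that is not regular lies within distance $5m_kR_k$ of $U^c$, and so is contained in $S_k$. One of the following must therefore occur:
\begin{enumerate}[label={(\alph*)},nosep]
\item the island of $z$ is not small;
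\item some vertex of $B(z,L_{k+1})$ is not $k$-good;
\item $\xi_{k+1}(z)=1$.
\end{enumerate}
Event (c) has probability $\frac13L_{k+2}^{-\gamma}$. By \eqref{eq:bad}, event (b) has probability at most $L_{k+1}^DL_{k+2}^{-2\gamma}\leq\frac13L_{k+2}^{-\gamma}$.

On (a), put $x_0=z$. Suppose that points $x_0,\dots,x_j$ of the island have been chosen, with $j<m_k$. The balls $B(x_i,2L_k)$, $i\leq j$, do not cover the island. By connectedness, it has an uncovered point $x_{j+1}$ within distance $3R_k$ of a covered one. In this way we find $m_k+1$ points of $A_k\cap B(z,4m_kR_k)$ at mutual distances greater than $2L_k$. For fixed points with this separation, the events $\{x_i\in A_k\}$ are independent by Lemma \ref{lem:local}. Since $\gamma\geq2D$, event (a) has probability at most
$$L_{k+1}^{Dm_k}L_{k+1}^{-\gamma(m_k+1)}\leq L_{k+1}^{-\gamma}L_{k+1}^{-\gamma m_k/2}\leq\tfrac13L_{k+2}^{-\gamma}.$$
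Adding the three bounds completes the induction.
\end{proof}

We can now finish the proof. As $U$ is a finite proper subset of a connected graph, for large $k$ every point of $U$ is within distance $R_k$ of $U^c$. Then no island is regular, $S_k=A_k$, and $A_{k+1}=\emptyset$. Combining \eqref{eq:start}, \eqref{eq:step} and \eqref{eq:sparse},
$$M(Q_b,U)\leq\sum_{k\geq0}\frac{2b}{L_{k+1}}\,\cE(f)\leq\frac{4b}{L_1}\,\cE(f).$$
By \eqref{eq:dual}, $\Var\langle h,g\rangle\geq(1-4/L_1)\Var\langle\varphi,g\rangle$, and every $g\in\R^U$ arises from some $f$. Since $L_1=\exp(\pi^2/(8\gamma\Delta\beta))$, this proves Theorem \ref{thm:cov}. \qed

\section{Proof of Theorem \ref{thm:convex}}\label{sec:convex}

We combine Eldan's stochastic localization \cite{Eldan} with a comparison argument of the type introduced by Hajek \cite{Hajek}. Let $h$ have law $\PP^\zeta$, and set $X=(\beta G_U^{-1})^{1/2}h$. The same linear map takes $\varphi$ to a standard Gaussian vector $N$.

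Let $(B_s)$ be an independent Brownian motion in $\R^U$, and let $(\mathcal F_s)$ be the filtration generated by $Y_s=sX+B_s$. By Bayes' formula, conditioning on $\mathcal F_s$ multiplies the weights \eqref{eq:model} by $\exp(\langle Y_s,X\rangle-s|X|^2/2)$. So the conditional law of $h$ is again of the form \eqref{eq:model}, with inverse temperature $(1+s)\beta$ and a random external field.

Define $\tau$ by $1+\tau=\beta^{-1/2}$, and assume that $\sqrt\beta\leq\min(\beta_0,1/2)$. Theorem \ref{thm:cov} yields
$$\Gamma_s:=\Cov(X\mid\mathcal F_s)\ \geq\ \sigma_sI,\qquad \sigma_s:=\frac{1-e^{-c_0/\sqrt\beta}}{1+s}\qquad(0\leq s\leq\tau).$$
The square integrable martingale $X_s=\EE[X\mid\mathcal F_s]-\EE X$ satisfies the filtering equation $dX_s=\Gamma_s\,d\widetilde B_s$. Here $\widetilde B_s=Y_s-\int_0^s\EE[X\mid\mathcal F_{s'}]\,ds'$ is a Brownian motion, and the equation follows from It\^o's formula applied to the explicit conditional law.

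Let $\Psi$ be convex and Lipschitz. Put $v_s=\int_s^\tau\sigma_{s'}^2\,ds'$ and $u(s,x)=\EE\,\Psi(x+\sqrt{v_s}\,N)$. For $s<\tau$ the function $u$ is smooth, is convex in $x$, and satisfies $\partial_su=-\frac12\sigma_s^2\operatorname{tr}\nabla^2u$. The drift of $u(s,X_s)$ is therefore
$$\tfrac12\operatorname{tr}\big((\Gamma_s^2-\sigma_s^2I)\,\nabla^2u(s,X_s)\big)\geq0 .$$
The stochastic integral is a martingale because $\nabla u$ is bounded. By Jensen's inequality,
$$\EE\,\Psi(X-\EE X)\ \geq\ \EE\,\Psi(X_\tau)\ \geq\ u(0,0)=\EE\,\Psi(\sqrt{v_0}\,N).$$
For small $\beta$ we have $\sqrt{v_0}=(1-e^{-c_0/\sqrt\beta})(1-\sqrt\beta)^{1/2}\geq1-\sqrt\beta$. The function $\lambda\mapsto\EE\,\Psi(\lambda N)$ is even and convex, hence nondecreasing for $\lambda\geq0$. This proves the theorem for Lipschitz convex functions. Every finite convex function is an increasing limit of such functions, so the general case follows by monotone convergence. \qed

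\section{Proof of Theorem \ref{thm:wall}}\label{sec:wall}

If $d_s>2$, then \eqref{eq:HK} gives $G_U(o,o)\leq\sum_np_n(o,o)<\infty$, and (i) follows from \eqref{eq:domination}.

From now on $d_s\leq2$, $\beta\leq\min(\beta_0,\beta_1)$, and $r$ is large. Constants may depend on $\beta$. We write the proof for $h$. It applies equally to $\varphi$, for which the conclusions of Theorems \ref{thm:cov} and \ref{thm:convex} are trivial and $\beta$ can be changed by scaling.

The estimate $\Var(h_o)\asymp\psi(r)$ follows from Theorem \ref{thm:cov} and Proposition \ref{prop:fractal}. We shall also use
\begin{equation}\label{eq:maxupper}
\EE\max_{x\in W}|h_x|\leq CH(r).
\end{equation}
To prove it, recall from \eqref{eq:domination} that each $\langle h,g\rangle$ is sub-Gaussian with variance parameter $\Var\langle\varphi,g\rangle$. If $d_s=2$, then \eqref{eq:maxupper} is the usual bound for the maximum of $Cr^{d_h}$ sub-Gaussian variables with parameter $C\log r$. If $d_s<2$, then $h_o$ has parameter at most $CH(r)^2$, and $h_x-h_y$ has parameter at most $\beta^{-1}\Reff(x,y)\leq Cd(x,y)^{d_w-d_h}$. For $0<\epsilon\leq1$, the set $W$ can be covered by $C\epsilon^{-d_h}$ balls of radius $\epsilon r$. So \eqref{eq:maxupper} follows from Dudley's entropy bound.

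By Markov's inequality, we can now fix a positive integer $s\leq CH(r)$ such that
\begin{equation}\label{eq:s}
\PP(\Sigma)\geq\tfrac12,\qquad\text{where }\Sigma=\{|h_x|\leq s\text{ for all }x\in W\}.
\end{equation}

\subsection{Lower bound}

If $B(x,\varrho)\subset U\setminus\{y\}$ with $\varrho\geq2$, then Proposition \ref{prop:fractal} gives
$$\Var(\varphi_x-\varphi_y)=\sup_{u\in\R^U\setminus\{0\}}\frac{(u_x-u_y)^2}{\beta\,\cE(u)}\geq\beta^{-1}\Reff\big(x,B(x,\varrho)^c\big)\geq c\,\psi(\varrho).$$
For $d_s<2$, apply this to two points of $W$ at distance $r$. For $d_s=2$, apply Sudakov's inequality to $cr^{d_h/2}$ points of $W$ at mutual distances greater than $\sqrt r$. In both cases $\EE\max_W\varphi\geq cH(r)$. Theorem \ref{thm:convex} then gives $\EE\max_Wh\geq cH(r)$.

We turn to the hard wall. If $d_s<2$, then for $x\in W$, Proposition \ref{prop:holley} and Theorem \ref{thm:convex} give
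$$\EE[h_x\mid\Omega^+]\geq\EE[h_x\mid h_x\geq0]\geq\EE\,h_x^+\geq\tfrac12\EE\,\varphi_x^+\geq cH(r).$$
The last step uses $B(x,r)\subset U$.

For $d_s=2$ we adapt the conditioning argument of \cite{BDZ,BDG}, with Theorem \ref{thm:convex} in place of Gaussian tail estimates. Let $L=r^\epsilon$, where $\epsilon\in(0,1/2)$ will be chosen below, and let $W'=B(o,r/2)$. For $y\in W'$, write $\PP_y$ and $\EE_y$ for conditioning on the field outside $B(y,L)$. Call $y$ \emph{low} if $\EE_yh_y\leq\log L$.

\textbf{Step 1.} Suppose that $y$ is low and that $h\geq0$ on the outer boundary of $B(y,L)$. Apply Theorem \ref{thm:convex} in the domain $B(y,L)$. Since $G_{B(y,L)}(y,y)\geq c\log L$, we get, with $N$ a standard normal variable,
$$\EE_yh_y^-\geq\EE\big(c\sqrt{\log L}\,N-\log L\big)^+\geq L^{-C}.$$
By Proposition \ref{prop:holley}, $\EE_y(h_y^-)^2$ is at most its value under zero boundary conditions on $B(y,L)$, which is at most $C\log L$. The Cauchy--Schwarz inequality then yields
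\begin{equation}\label{eq:dip}
\PP_y(h_y<0)\geq L^{-C_1},
\end{equation}
where $C_1$ does not depend on $\epsilon$.

\textbf{Step 2.} We need a crude lower bound on $\PP(\Omega^+)$. By pigeonholing, there is an integer $r'\in[r,2r]$ such that at most $Cr^{d_h-1}$ edges leave $B(o,r')$. Let $w$ equal $s$ on $B(o,r')$ and $0$ elsewhere. Then $\Sigma+w\subset\Omega^+$. Since $\Sigma$ is symmetric under $h\mapsto-h$,
$$\PP(\Omega^+)\geq e^{-\beta\cE(w)/2}\,\EE\Big[\mathbf 1_\Sigma\cosh\Big(\beta\sum_e\nabla_eh\,\nabla_ew\Big)\Big]\geq\tfrac12e^{-\beta\cE(w)/2}.$$
Thus $\Lambda:=-\log\PP(\Omega^+)\leq Cr^{d_h-1}(\log r)^2$.

\textbf{Step 3.} Split $W'$ into at most $CL^{d_h}$ classes, in each of which the mutual distances exceed $2L+2$. Let $\nu$ be the number of low points in one class. The field outside the balls $B(y,L)$ of this class determines $\nu$, and conditionally on it the fields inside these balls are independent. By \eqref{eq:dip},
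$$\PP(\nu\geq n\mid\Omega^+)\leq\exp\big(\Lambda-nL^{-C_1}\big),$$
so that $\EE[\nu\mid\Omega^+]\leq L^{C_1}(\Lambda+1)$. Take $\epsilon=1/(2d_h+2C_1)$ and sum over the classes. Given $\Omega^+$, the expected number of low points is at most $Cr^{d_h-1/2}(\log r)^2\leq|W'|/2$.

Finally, adding the wall inside $B(y,L)$ can only raise the conditional mean of $h_y$, by Proposition \ref{prop:holley}. Since $h\geq0$ on $W$ under $\Omega^+$, we conclude that
$$\EE\Big[\sum_{y\in W}h_y\ \Big|\ \Omega^+\Big]\geq\log L\sum_{y\in W'}\PP(y\text{ is not low}\mid\Omega^+)\geq\frac\epsilon2\,|W'|\log r\geq c\,|W|\log r .$$

\subsection{Upper bound}

The upper bound on the maximum is \eqref{eq:maxupper}. For the hard wall, raise the boundary condition outside $U$ from $0$ to $s$. By Proposition \ref{prop:holley} this raises the conditioned field. The new field has the law of $s+h$ given that $h\geq-s$ on $W$. By \eqref{eq:s}, this event has probability at least $1/2$. Hence for every $x\in W$,
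$$\EE[h_x\mid\Omega^+]\leq s+2\,\EE|h_x|\leq CH(r).$$
This completes the proof of Theorem \ref{thm:wall}. \qed

\appendix

\section{Appendix}

\subsection{Lattice Gaussians}

Let $Q$ be a positive definite $j\times j$ matrix, and write $Q(x)=\langle x,Qx\rangle$. The \emph{lattice Gaussian} with form $Q$ and center $w\in\R^j$ gives weight $e^{-Q(x-w)/2}$ to $x\in\Z^j$. Let $\Theta(w)$ be its total weight and $\Cov_{Q,w}$ its covariance matrix. Changing $w$ is the same as applying a linear tilt.

\begin{proposition}\label{prop:poisson}
Let $x$ and $q$ be centered lattice Gaussians with forms $Q$ and $4\pi^2Q^{-1}$. Then for all $w,g\in\R^j$,
\begin{gather}
\Theta(w)\leq\Theta(0),\label{eq:thetamax}\\
\EE\,e^{\langle x,g\rangle}\leq e^{\langle g,Q^{-1}g\rangle/2},\qquad\Var\langle x,g\rangle\leq\langle g,Q^{-1}g\rangle,\label{eq:domination}
\end{gather}
and $\Var\langle x,Qw\rangle=Q(w)-4\pi^2\,\EE\langle q,w\rangle^2$.
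\end{proposition}

\begin{proof}
Poisson summation gives $\Theta(w)/\Theta(0)=\EE\cos(2\pi\langle q,w\rangle)$. Completing the square gives $\EE\,e^{\langle x,Qw\rangle}=e^{Q(w)/2}\,\Theta(w)/\Theta(0)$. The claims follow from these two identities and their second order expansions at $w=0$.
\end{proof}

The next result is due to Regev and Stephens-Davidowitz \cite{RSD}; see \cite{FP} for earlier inequalities related to part (ii). We include their argument for part (i).

\begin{proposition}\label{prop:RSD}
\begin{enumerate}[label={(\roman*)}]
\item $\Cov_{Q,w}\geq\Cov_{Q,0}$ for every $w\in\R^j$.
\item If $Q\geq Q'>0$, then $\Cov_{Q,0}\leq\Cov_{Q',0}$.
\end{enumerate}
\end{proposition}

\begin{proof}
(i): For $\sigma\in\{0,1\}^j$, let $v_\sigma(w)=\sum_{x\in\sigma+2\Z^j}e^{-Q(x-w)/4}$. The map $(x,x')\mapsto(x+x',x-x')$ is a bijection from $\Z^j\times\Z^j$ onto the pairs of equal parity. The parallelogram law therefore gives
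$$\Theta(w)\Theta(z)=\langle v(w+z),v(w-z)\rangle .$$
In particular $|v(w)|^2=\Theta(w)\Theta(0)$. By the Cauchy--Schwarz inequality,
$$\Theta(w)^2\Theta(z)^2\leq\Theta(w+z)\,\Theta(w-z)\,\Theta(0)^2 .$$
Take logarithms and expand to second order in $z$ to get $\nabla^2\log\Theta(w)\geq\nabla^2\log\Theta(0)$. This is the claim, because $\nabla^2\log\Theta(w)=Q\Cov_{Q,w}Q-Q$.

(ii): Let $x$ be centered with form $Q'$, and let $y=(Q-Q')^{1/2}x+N$, where $N$ is an independent standard Gaussian vector. Given $y$, the vector $x$ is a lattice Gaussian with form $Q$. By (i), $\Cov(x)\geq\EE\Cov(x\mid y)\geq\Cov_{Q,0}$.
\end{proof}

\subsection{Monotonicity and resistance estimates}

These facts are needed only for the application to fractal graphs. The first is a standard consequence of Holley's criterion \cite{Holley} and its continuous version.

\begin{proposition}\label{prop:holley}
Consider the real or integer-valued free field on a finite set, with boundary condition $\eta$, conditioned to lie above a floor $(a_x)$, where $a_x=-\infty$ is allowed. Its law is stochastically increasing in $\eta$ and in $(a_x)$.
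\end{proposition}

\begin{proposition}\label{prop:fractal}
Let $\cG$ be a fractal graph with $d_s\leq2$. For all $x,y\in V$ and $r\geq2$:
\begin{enumerate}[label={(\roman*)}]
\item $\Reff(B(x,r),B(x,2r)^c)\geq cr^{d_w-d_h}$, and $G_{B(x,r)}(x,x)=\Reff(x,B(x,r)^c)\geq c\,\psi(r)$.
\item If $d_s<2$, then $\Reff(x,y)\leq Cd(x,y)^{d_w-d_h}$.
\item $G_{B(x,r)}(y,y)\leq C\psi(r)$.
\end{enumerate}
\end{proposition}

\begin{proof}
The resistance estimate for annuli is part of the characterization of \eqref{eq:HK} by Grigor'yan and Telcs \cite{GT}. One passes from any fixed ratio of radii to the ratio $2$ by covering $B(x,r)$ with boundedly many smaller balls. Adding the resistances of disjoint annuli gives the second estimate in (i). Part (ii) is proved in \cite{BCK}.

For (iii), take $n_0=\lceil Cr^{d_w}\rceil$ with $C$ large. By \eqref{eq:HK}, the walk lies in $B(x,r)$ at time $n_0$ with probability at most $1/2$, whatever its starting point. The killed kernel at time $n\geq n_0$ is thus at most $Cn_0^{-d_h/d_w}2^{-n/n_0}$. The times $n\geq n_0$ contribute at most $Cr^{d_w-d_h}$ to the Green's function, and the earlier times contribute at most $\sum_{n<n_0}p_n(y,y)\leq C\psi(r)$.
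\end{proof}

\end{document}
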